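\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
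\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}

\begin{document}

\begin{abstract}
Let $K$ be any number field. We prove that no algorithm decides whether all members of a one-parameter family of varieties over $K$ have a rational point. More generally, any block of universal quantifiers over $K$ can be traded for a single one, at the cost of extra existential quantifiers. In particular, $\Z$ is defined in $K$ by one universal quantifier followed by existential ones. For fields that are not totally real, these statements were previously available only under conjectures such as $abc$. Along the way we show that the finite subsets of $K$ are exactly the fibres of one Diophantine set.
\end{abstract}

\title{One universal quantifier suffices over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

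Hilbert's tenth problem over a number field $K$ asks for an algorithm that decides whether a variety has a $K$-rational point. A negative answer for $K=\Q$ was announced by OpenAI \cite{Ope26}. Bhargava and Burungale then proved that $\Z$ is Diophantine in $\Q$ \cite{BB26a}, and more generally in every totally real number field \cite{BB26b}. These works rest on a height bound that comes from modularity. For the remaining number fields that bound is not known, and the results of \cite{PV26} and \cite[Corollary 1.4]{BB26b} assume the $abc$ conjecture in its place.

In this article we work over an arbitrary number field and assume no conjecture. We show that the existence of rational points becomes undecidable as soon as a single variety is replaced by a one-parameter family.

\subsection{Rational points in families}
For each integer $m\geq 0$ there is the following decision problem.

\begin{problem}\label{prob}
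Given a polynomial $G\in K[T_1,\dots,T_m,Y_1,\dots,Y_r]$, decide whether the equation $G(\mathbf{t},\bfy)=0$ has a solution $\bfy\in K^r$ for every $\mathbf{t}\in K^m$.
\end{problem}

Equivalently, one has to decide whether a morphism $X\rightarrow\mathbb{A}^m$ is surjective on $K$-points. The case $m=0$ is Hilbert's tenth problem, and undecidability for one value of $m$ implies it for all larger values.

Julia Robinson \cite{Rob59} proved that the first-order theory of $K$ is undecidable. Poonen \cite{Poo09a} gave a universal-existential definition of the ring of integers $\cO_K$, which for $K=\Q$ has two universal quantifiers. Koenigsmann \cite{Koe16} and Park \cite{Par13} showed that $K\setminus\cO_K$ is Diophantine. Together with the negative solution of Hilbert's tenth problem over $\cO_K$ \cite{KP24,ABHS25}, this makes Problem \ref{prob} undecidable for large $m$. The argument spends one parameter on each unknown of an equation over $\cO_K$. For example, Daans \cite{Daa24} obtains $m=9$ for $K=\Q$ in this way.

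The case $m=1$ was singled out by Cornelissen and Zahidi \cite{CZ07}, who treated it for $K=\Q$ under a conjecture on elliptic divisibility sequences. We settle it for all number fields.

\begin{theorem}\label{thm:undecidable}
For every number field $K$, Problem \ref{prob} is undecidable for $m=1$. More precisely, there is a polynomial $G\in K[X,T,Y_1,\dots,Y_r]$ such that the set
$$\{n\in\N\mid \forall t\in K\ \exists\bfy\in K^r\colon G(n,t,\bfy)=0\}$$
is not computable.
\end{theorem}

\begin{corollary}\label{cor:maps}
For every number field $K$, there is no algorithm that decides whether a given polynomial map $K^n\rightarrow K^2$ is surjective.
\end{corollary}

\subsection{Definitions with one universal quantifier}
We call $A\subset K^n$ \emph{$\forall_m\exists$-definable} if there is a polynomial $G$ over $K$ such that
$$A=\{\bfx\in K^n\mid\forall\mathbf{t}\in K^m\ \exists\bfy\in K^r\colon G(\bfx,\mathbf{t},\bfy)=0\}.$$
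For $m=0$ these are the Diophantine sets. Theorem \ref{thm:undecidable} is a consequence of the next result, which shows that the resulting hierarchy stops at $m=1$.

\begin{theorem}\label{thm:collapse}
Let $K$ be a number field and let $A\subset K^n$. Then $A$ is $\forall_1\exists$-definable in each of the following cases:
\begin{enumerate}
\item $A$ is $\forall_m\exists$-definable for some $m$;
\item the complement of $A$ is recursively enumerable.
\end{enumerate}
In particular, $\Z$, $\Q$ and $\cO_K$ are $\forall_1\exists$-definable in $K$.
\end{theorem}

The proof stores many numbers in one element of $K$. For a set $R\subset K\times K^n$ and $t\in K$, we write $R(t)\subset K^n$ for the fibre of $R$ above $t$.

\begin{theorem}\label{thm:storing}
Let $K$ be a number field.
\begin{enumerate}
\item There is a Diophantine set $W\subset K\times K$ such that the fibres $W(t)$ are exactly the finite subsets of $K$.
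\item For every $n\geq1$ there is a Diophantine set $D_n\subset K\times K^n$ with the following properties. Every fibre $D_n(t)$ is finite and meets $\N^n$, and for every $\bfa\in\N^n$ there is $t\in K$ with $D_n(t)=\{\bfa\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For totally real $K$, every recursively enumerable set is Diophantine \cite[Corollary 1.1]{BB26b}, and the theorems above follow from this. To our knowledge they are new for every other number field, starting with $\Q(\sqrt{-1})$. We do not solve Hilbert's tenth problem over these fields. It is now the only case of Problem \ref{prob} left open.
\end{remark}

\subsection{The method}
We take one ingredient from the recent preprint \cite{BB26b}, namely Theorem \ref{thm:Phi} below. It provides a Diophantine set that contains $\cO_K$ and has no poles of odd order. A predicate of this kind was proposed by Pheidas \cite{Phe00}. Unlike the height bound, it is available over every number field.

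With this predicate we can require that the primes at which a point meets a divisor with odd multiplicity lie in a given finite set. As in the work of Darmon and Granville \cite{DG95}, Faltings's theorem then leaves finitely many points. We have no bound for their heights, and we do not need one. The value of a universally quantified variable may be chosen after this finite set has been fixed, so it can carry one further prime for each unwanted point, and these primes remove them. The main difficulty is to make a single variable do both jobs. For this we use primitive divisors on an elliptic curve of rank one, a tool employed for definability in \cite{Poo02,CZ07}. The passage from finite sets to natural numbers adapts a classical idea, see \cite{Rob62}.

\subsection{Structure of the paper}
Section \ref{sec:notation} fixes notation and states the results that we quote. In Section \ref{sec:odd} we show that Boolean conditions on primes of odd multiplicity, as well as their negations, are Diophantine. Section \ref{sec:elliptic} uses an elliptic curve to extract any number of parameters from one. Section \ref{sec:finite} contains the proof of Theorem \ref{thm:storing}, and the other results are deduced in Section \ref{sec:quantifiers}.

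\section{Notation and background}\label{sec:notation}

\subsection{Number fields}
We write $\N=\{0,1,2,\dots\}$. Throughout, $K$ is a number field and $\omega_1,\dots,\omega_d$ is a basis of $K$ over $\Q$. Notions of computability for subsets of $K^n$ refer to coordinates in this basis. A \emph{prime} is a nonzero prime ideal $\fp$ of $\cO_K$. Its normalized valuation is $v_\fp$, with $v_\fp(0)=\infty$, and the completion is $K_\fp$.

\subsection{Diophantine sets}
A subset of $K^n$ is \emph{Diophantine} if it is the projection of the set of solutions in $K^{n+r}$ of finitely many polynomial equations over $K$. One equation suffices, since $f=g=0$ is equivalent to $f^2-\delta g^2=0$ for a nonsquare $\delta\in K$. Diophantine sets are closed under finite unions, finite intersections, products and projections, and the condition $x\neq0$ is Diophantine. We call a set \emph{bi-Diophantine} if both it and its complement are Diophantine.

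For an elliptic curve $E$ in Weierstrass form we regard $E(K)$ as a subset of $K^2$, representing the origin $O$ by a fixed pair that is not on the curve. The graph of the group law is then Diophantine.

\subsection{Results from the literature}
We use Faltings's theorem \cite{Fal83} that a curve of genus at least two has finitely many $K$-points. We also use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR61,Mat70} that every recursively enumerable subset of $\N^n$ is the projection of the zero set in $\N^{n+r}$ of a polynomial over $\Z$. The other inputs are the following.

\begin{theorem}[{Bhargava--Burungale \cite[\S1.3 and Lemma A.3]{BB26b}}]\label{thm:Phi}
There are a finite set $S_0$ of primes and a Diophantine set $\Phi$ with $\cO_K\subset\Phi\subset K$ such that $v_\fp(y)$ is not a negative odd integer for any $y\in\Phi$ and $\fp\notin S_0$.
\end{theorem}

\begin{theorem}[Poonen \cite{Poo09b}]\label{thm:nonsquares}
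The set of nonsquares in $K$ is Diophantine.
\end{theorem}

\begin{theorem}[Koymans--Pagano \cite{KP25}, Zywina \cite{Zyw25}]\label{thm:rankone}
There is an elliptic curve $E$ over $K$ such that $E(K)$ has rank one.
\end{theorem}

\begin{theorem}[Silverman \cite{Sil88}, Cheon--Hahn \cite{CH99}]\label{thm:primitive}
Let $P_0$ be a $K$-point of infinite order on an elliptic curve over $K$. For every sufficiently large integer $n$ there is a prime of good reduction modulo which $P_0$ has order exactly $n$.
\end{theorem}

\begin{notation}\label{not:S}
We fix $\Phi$ and $S_0$ as in Theorem \ref{thm:Phi}, and an elliptic curve
$$E\colon y^2=x^3+\alpha x+\beta,\qquad\alpha,\beta\in\cO_K,$$
of rank one. We fix a positive integer $M$ such that the set $S$ of primes dividing $M$ contains $S_0$, contains the primes dividing $2(4\alpha^3+27\beta^2)$, and generates the class group of $K$.
\end{notation}

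Because $S$ generates the class group, we can prescribe the valuations of an element of $K^\times$ at all primes outside $S$, provided that almost all of them are zero.

\section{Primes of odd multiplicity}\label{sec:odd}

In this section we represent finite sets of primes by elements of $K$, and we show that the basic operations on these sets are Diophantine.

\begin{definition}
For $a\in K^\times$ we put
$$\Delta(a)=\{\fp\notin S\mid v_\fp(a)\text{ is odd}\}.$$
We let $\Delta^+(a)$ and $\Delta^-(a)$ be the subsets of $\Delta(a)$ on which $v_\fp(a)$ is positive and negative, respectively. For $a=0$ all three sets are empty. For $a\in K^\times$ we also put
$$J(a)=\{y\in K\mid v_\fp(y)>0\text{ for all }\fp\in\Delta(a)\}.$$
\end{definition}

For $a,b\in K^\times$ the set $\Delta(ab)$ is the symmetric difference of $\Delta(a)$ and $\Delta(b)$. Every finite set $\Sigma$ of primes outside $S$ is of the form $\Delta(a)$ with $a\in K^\times$. By the finiteness of the class group and the unit theorem,
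\begin{equation}\label{eq:selmer}
\{a\in K^\times\mid\Delta(a)\subset\Sigma\}\text{ is a finite union of cosets of }K^{\times2}.
\end{equation}

\subsection{Vanishing at the primes of odd multiplicity}
The next lemma is a variant of the local predicates in \cite{KPV26} and \cite{BB26b}, which go back to \cite{Phe00}. The device of certifying a unit by writing it as $1-z'$ is taken from \cite{KPV26}. We need a description that is exact for every $a$.

\begin{lemma}\label{lem:J}
The set $\{(a,y)\in K^\times\times K\mid y\in J(a)\}$ is Diophantine.
\end{lemma}

\begin{proof}
For $a\in K^\times$ let
$$I(a)=\{z\in K\mid\text{there is }r\in aK^{\times2}\text{ with }r\in\Phi\text{ and }Mz^2/r\in\Phi\}.$$
The relation $z\in I(a)$ is Diophantine in $(a,z)$. It therefore suffices to prove that
\begin{equation}\label{eq:J}
y\in J(a)\iff y(1-z')=z\text{ for some }z,z'\in I(a)+I(a).
\end{equation}

Let $z\in I(a)$ be nonzero, with witness $r$, and let $\fp\in\Delta(a)$. Then $v_\fp(r)$ is odd, so it is positive because $r\in\Phi$. Likewise $v_\fp(Mz^2/r)=2v_\fp(z)-v_\fp(r)$ is odd, hence positive. Thus $v_\fp(z)>0$. As $J(a)$ is an additive group, we get $I(a)+I(a)\subset J(a)$. On the right of \eqref{eq:J}, the element $1-z'$ is therefore a unit at each $\fp\in\Delta(a)$, and so $y\in J(a)$.

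For the converse, let $\fa$ be the product of the primes in $\Delta(a)$. Write $(a)=\fa\fs\fc^2$, where $\fs$ is a product of distinct primes of $S$ and $\fc$ is a fractional ideal. Choose $s_1,s_2\in K^\times$ such that $\fb_1=s_1\fc$ and $\fb_2=s_2\fc$ are coprime integral ideals. The element $r_j=as_j^2$ generates $\fa\fs\fb_j^2$, so $r_j\in\cO_K\subset\Phi$. Since $M\in\fs$, every $z\in\fa\fb_j$ satisfies $Mz^2/r_j\in\cO_K\subset\Phi$. Hence $\fa\fb_j\subset I(a)$, and
$$\fa=\fa\fb_1+\fa\fb_2\subset I(a)+I(a).$$
Now let $y\in J(a)$. The ideal $\{b\in\cO_K\mid by\in\fa\}$ is coprime to $\fa$, because $v_\fp(y)\geq1$ for all $\fp$ dividing $\fa$. So it contains an element $1-z'$ with $z'\in\fa$, and we can take $z=y(1-z')\in\fa$.
\end{proof}

\subsection{Boolean conditions}

\begin{lemma}\label{lem:operations}
The following conditions on $a,b,c\in K^\times$ and $y\in K$ are Diophantine:
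\begin{enumerate}
\item $\Delta(a)=\emptyset$, and also $\Delta(a)\neq\emptyset$;
\item $\Delta(a)\cap\Delta(b)=\emptyset$;
\item $\Delta(c)=\Delta(a)\cap\Delta(b)$;
\item $\Delta(a)=\Delta^+(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:selmer} there are $\varepsilon_1,\dots,\varepsilon_h\in K^\times$ such that $\Delta(a)=\emptyset$ if and only if some $\varepsilon_ia$ is a square. The negation says that all $\varepsilon_ia$ are nonsquares, which is Diophantine by Theorem \ref{thm:nonsquares}.

(2) If the two sets are disjoint, the Chinese remainder theorem gives $z\in J(a)$ with $1-z\in J(b)$. Conversely, such a $z$ forces them to be disjoint, as $z$ and $1-z$ cannot both have positive valuation at one prime. Now apply Lemma \ref{lem:J}.

(3) The equality holds if and only if $\Delta(c)$, $\Delta(ac)$ and $\Delta(bc)$ are pairwise disjoint. Indeed, $\Delta(c)$ is disjoint from the other two exactly when it lies in $\Delta(a)\cap\Delta(b)$. In that case the other two sets are $\Delta(a)\setminus\Delta(c)$ and $\Delta(b)\setminus\Delta(c)$.

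(4) For $y=0$ this is (1). For $y\neq0$ we claim that the equality is equivalent to
$$y\in J(a)\quad\text{and}\quad 1/y\in J(ay).$$
If $\Delta(a)=\Delta^+(y)$, then $\Delta(ay)=\Delta^-(y)$ and both conditions hold. Conversely, the conditions say that $v_\fp(y)$ is positive on $\Delta(a)$ and negative on $\Delta(ay)$. These two sets are then disjoint, so their union is their symmetric difference $\Delta(y)$. Hence $\Delta(a)=\Delta^+(y)$.
\end{proof}

\begin{proposition}\label{prop:boolean}
Let $B(y_1,\dots,y_n)$ be a fixed expression built from the sets $\Delta(y_i)$, $\Delta^+(y_i)$ and $\Delta^-(y_i)$ by unions, intersections and differences. Then
$$\{\bfy\in K^n\mid B(\bfy)=\emptyset\}$$
is bi-Diophantine.
\end{proposition}

\begin{proof}
We show by induction on $B$ that the relation $\Delta(c)=B(\bfy)$ is Diophantine in $(c,\bfy)\in K^\times\times K^n$. For $\Delta^+(y_i)$ this is Lemma \ref{lem:operations}(4). The same applies to $\Delta^-(y_i)$, which is empty if $y_i=0$ and equals $\Delta^+(1/y_i)$ otherwise. All other expressions are obtained from these by intersections and symmetric differences. Every finite set of primes outside $S$ is of the form $\Delta(a)$, so we may represent the operands by existentially quantified elements of $K^\times$. Intersections are then handled by Lemma \ref{lem:operations}(3), and symmetric differences by multiplication together with Lemma \ref{lem:operations}(1). The proposition follows by imposing either $\Delta(c)=\emptyset$ or $\Delta(c)\neq\emptyset$.
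\end{proof}

In particular, any Boolean combination of inclusions between such expressions is bi-Diophantine.

\begin{example}
The set $\{y\in K\mid\Delta^-(y)=\emptyset\}$, consisting of the elements whose denominator is a square away from $S$, is bi-Diophantine.
\end{example}

\section{Several parameters from one}\label{sec:elliptic}

The goal of this section is Proposition \ref{prop:parameters}, which turns one parameter into any number of them. The new parameters will not be arbitrary elements of $K$, but they can be made to satisfy any finite set of local conditions outside $S$.

\subsection{Finite sets of points on the elliptic curve}
Let $P_0$ generate $E(K)$ modulo torsion. The point $P_0$ has only one order modulo each prime, so the prime in Theorem \ref{thm:primitive} lies outside $S$ once $n$ is large. Choose a positive multiple $e$ of $\#E(K)_{\mathrm{tors}}$ such that every integer $n\geq e$ is the order of $P_0$ modulo a prime outside $S$. We put
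$$P=eP_0,\qquad\Gamma=eE(K)=\Z P.$$
The group $\Gamma$ is infinite cyclic and Diophantine. For each $n\geq1$ we fix a prime $\fq_n\notin S$ modulo which $P_0$ has order $2en$. Then $P$ has order $2n$ modulo $\fq_n$.

Let $Q\in\Gamma\setminus\{O\}$. Its coordinate $y(Q)$ is nonzero, since $Q$ is not a torsion point. For $\fp\notin S$, we have $v_\fp(y(Q))<0$ exactly when $Q$ reduces to $O$, and $v_\fp(y(Q))>0$ exactly when $Q$ reduces to a point of order two. Consequently, for all positive integers $n$ and $j$,
\begin{equation}\label{eq:primitive}
v_{\fq_n}(y(nP))>0,\qquad\text{and}\qquad v_{\fq_n}(y(jP))=0\ \text{ if }n\nmid j.
\end{equation}

\begin{definition}
For $t\in K$ we let $F(t)$ be the set of $Q\in\Gamma\setminus\{O\}$ such that
$$\Delta(y(Q))\subset\Delta^+(t)\qquad\text{and}\qquad\Delta^-(t)\cap\Delta^+\bigl(t\,y(Q)^2\bigr)=\emptyset.$$
\end{definition}

By Proposition \ref{prop:boolean}, both $Q\in F(t)$ and $Q\notin F(t)$ are Diophantine conditions on $(t,Q)\in K\times(\Gamma\setminus\{O\})$. Note also that $F(t)=-F(t)$. In the next lemma, the zeros of $t$ make $F(t)$ finite and the poles of $t$ remove unwanted points.

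\begin{lemma}\label{lem:F}
The set $F(t)$ is finite for every $t\in K$. Moreover, if $N$ is a finite set of positive integers that is closed under taking positive divisors, then there is $t\in K$ with
$$F(t)=\{\pm jP\mid j\in N\}.$$
\end{lemma}

\begin{proof}
For a finite set $\Sigma$ of primes outside $S$, let
$$H(\Sigma)=\{Q\in\Gamma\setminus\{O\}\mid\Delta(y(Q))\subset\Sigma\}.$$
By \eqref{eq:selmer}, each $Q\in H(\Sigma)$ has $y(Q)=\delta w^2$, with $w\in K$ and with $\delta$ in a finite subset of $K^\times$ depending only on $\Sigma$. So $Q$ comes from a $K$-point on one of the finitely many curves
$$\delta^2w^4=x^3+\alpha x+\beta.$$
Their projective closures are smooth plane quartics, which have genus three. Hence $H(\Sigma)$ is finite by Faltings's theorem. Since $F(t)\subset H(\Delta^+(t))$, this proves the first claim.

Now let $N$ be given, and put
$$\Sigma=\bigcup_{j\in N}\Delta(y(jP)),\qquad N'=\{n\geq1\mid nP\in H(\Sigma),\ n\notin N\},\qquad\Sigma'=\{\fq_n\mid n\in N'\}.$$
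All three sets are finite. No element of $N'$ divides an element of $N$, so \eqref{eq:primitive} gives
\begin{equation}\label{eq:units}
v_\fq(y(jP))=0\qquad\text{for all }\fq\in\Sigma'\text{ and }j\in N.
\end{equation}
In particular $\Sigma$ and $\Sigma'$ are disjoint. Choose $t\in K^\times$ with valuation $1$ on $\Sigma$, valuation $-1$ on $\Sigma'$, and valuation $0$ at all other primes outside $S$. Then $\Delta^+(t)=\Sigma$ and $\Delta^-(t)=\Sigma'$, so
$$F(t)\subset H(\Sigma)=\{\pm nP\mid n\in N\cup N'\}.$$
If $j\in N$, then $t\,y(jP)^2$ has valuation $-1$ at every prime of $\Sigma'$ by \eqref{eq:units}, and therefore $jP\in F(t)$. If $n\in N'$, then
$$v_{\fq_n}\bigl(t\,y(nP)^2\bigr)=2v_{\fq_n}(y(nP))-1$$
is odd and positive by \eqref{eq:primitive}, and therefore $nP\notin F(t)$.
\end{proof}

\subsection{Tuples of points}
We recover a tuple of points from $F(t)$ by locating the ends of several arithmetic progressions. Such an end exists for every $t$, and for suitable $t$ it is unique.

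\begin{lemma}\label{lem:tuples}
For every $k\geq1$ there is a Diophantine set $R_k\subset K\times\Gamma^k$ with finite nonempty fibres $R_k(t)$, such that for all positive integers $n_1,\dots,n_k$ there is $t\in K$ with
$$R_k(t)=\{(n_1P,\dots,n_kP)\}.$$
\end{lemma}

\begin{proof}
The set $P+2\Gamma$ of odd multiples of $P$ is Diophantine. For $0\leq i\leq k$, let $L_i(t)$ be the set of $U\in P+2\Gamma$ satisfying one of the following conditions:
\begin{itemize}
\item $2^iU\in F(t)$ and $2^i(U+2P)\notin F(t)$;
\item $U=P$ and $2^iP\notin F(t)$.
\end{itemize}
All points tested here are nonzero, so the relation $U\in L_i(t)$ is Diophantine. As $F(t)$ is finite, so is $L_i(t)$. It is also nonempty: either the second condition holds for $U=P$, or the first holds for $U=bP$, where $b$ is the largest odd integer with $2^ibP\in F(t)$.

Let $R_k(t)$ be the set of $(Q_1,\dots,Q_k)\in\Gamma^k$ for which there exist $U_0\in L_0(t),\dots,U_k\in L_k(t)$ with
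$$2Q_i=U_{i-1}-U_i\qquad(1\leq i\leq k).$$
Each choice of the $U_i$ determines exactly one tuple, so $R_k(t)$ is finite and nonempty.

Given $n_1,\dots,n_k$, put $a_i=1+2\sum_{j>i}n_j$. These are odd integers with $a_0>a_1>\dots>a_k=1$. Hence
$$N=\{2^ib\mid 0\leq i\leq k,\ b\text{ odd},\ 1\leq b\leq a_i\}$$
is closed under taking positive divisors. Choose $t$ for this set as in Lemma \ref{lem:F}. For odd $b$ we then have $2^ibP\in F(t)$ if and only if $|b|\leq a_i$. Thus $L_i(t)=\{a_iP\}$, and the claim follows from $a_{i-1}-a_i=2n_i$.
\end{proof}

\subsection{A dense set of parameters}
To pass from points to field elements we use ratios of a local parameter, in the manner of Denef \cite{Den78}.

\begin{proposition}\label{prop:parameters}
There is a subset $\cP\subset K$ with the following properties.
\begin{enumerate}
\item For every finite set $\Sigma$ of primes outside $S$, the set $\cP$ is dense in $\prod_{\fp\in\Sigma}K_\fp$.
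\item For every $k\geq1$ there is a Diophantine set $V_k\subset K\times K^k$ with finite nonempty fibres, such that for every $\bfa\in\cP^k$ there is $t\in K$ with $V_k(t)=\{\bfa\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $z(Q)=x(Q)/y(Q)$ for $Q\in\Gamma\setminus\{O\}$, and $z(O)=0$. Define $\lambda\colon\Gamma^{d+2}\rightarrow K$ by
$$\lambda(Q_0,\dots,Q_{d+1})=\sum_{i=1}^d\omega_i\,\frac{z(Q_i)-z(Q_0)}{z(Q_{d+1})}$$
if $z(Q_{d+1})\neq0$, and by $0$ otherwise. The graph of $\lambda$ is Diophantine. Let $\cP$ be the set of values of $\lambda$ on tuples of positive multiples of $P$. For (2), split each tuple in $R_{k(d+2)}(t)$ into $k$ blocks of length $d+2$, and let $V_k(t)$ be the set of tuples obtained by applying $\lambda$ to each block. Lemma \ref{lem:tuples} gives the required properties.

For (1), take $\gamma\in K$ and write $\gamma=\sum_{i=1}^d\omega_i(n_i-n_0)/n_{d+1}$ with positive integers $n_0,\dots,n_{d+1}$. The function $z$ is a local parameter at $O$. So for $n\geq1$ the rational function $Q\mapsto z(nQ)/z(Q)$ is regular at $O$, with value $n$. For every prime $\fp$ the group $E(K_\fp)$ is profinite, so $j!P$ tends to $O$ in $E(K_\fp)$ as $j\rightarrow\infty$. It follows that
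$$\lambda(n_0\,j!P,\dots,n_{d+1}\,j!P)\longrightarrow\gamma\qquad\text{in }K_\fp$$
for every $\fp$. The closure of $\cP$ in $\prod_{\fp\in\Sigma}K_\fp$ thus contains $K$, which is dense by weak approximation.
\end{proof}

\section{The finite subsets of a number field}\label{sec:finite}

We now describe all finite subsets of $K$ with three parameters. The parameters are chosen one after another, each subject to finitely many open local conditions, so they can be taken from $\cP$.

Fix $\pi\in\cO_K$ with valuation $1$ at some prime, and put $f(X)=X^5-\pi$. This polynomial is separable and has no root in $K$.

\begin{definition}
For $u,w,c\in K$ we put
$$Y(u,w,c)=\{x\in K\mid\Delta(f(x))\subset\Delta(u)\ \text{ and }\ \Delta(w)\cap\Delta^+(x-c)=\emptyset\}.$$
\end{definition}

\begin{proposition}\label{prop:Y}
The relation $x\in Y(u,w,c)$ is bi-Diophantine in $(x,u,w,c)$, and every set $Y(u,w,c)$ is finite. Every finite subset of $K$ equals $Y(u,w,c)$ for some $u,w,c\in\cP$.
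\end{proposition}

\begin{proof}
The first assertion follows from Proposition \ref{prop:boolean}. By \eqref{eq:selmer}, each element of
$$Y_0(u)=\{x\in K\mid\Delta(f(x))\subset\Delta(u)\}$$
is the $x$-coordinate of a $K$-point on one of finitely many curves $\delta y^2=f(x)$. These curves have genus two, so $Y_0(u)$ is finite, and hence so is $Y(u,w,c)$.

Let $A\subset K$ be finite. We apply Proposition \ref{prop:parameters}(1) three times.
\begin{enumerate}
\item Choose $u\in\cP$ with valuation $1$ at each prime in $\bigcup_{a\in A}\Delta(f(a))$. Then $A\subset Y_0(u)$, and $A'=Y_0(u)\setminus A$ is finite.
\item Choose pairwise distinct primes $\fp_x\notin S$ for $x\in A'$, such that $v_{\fp_x}(x-a)=0$ for all $a\in A$. Choose $w\in\cP$ with valuation $1$ at each $\fp_x$.
\item Choose $c\in\cP$ such that $v_{\fp_x}(x-c)=1$ for every $x\in A'$, and such that $v_\fp(a-c)<0$ for all $a\in A$ and all remaining primes $\fp\in\Delta(w)$. This is one nonempty open condition at each prime of the finite set $\Delta(w)$.
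\end{enumerate}
For $x\in A'$ the prime $\fp_x$ lies in $\Delta(w)\cap\Delta^+(x-c)$, so $x\notin Y(u,w,c)$. For $a\in A$, the element $a-c=(a-x)+(x-c)$ has valuation $0$ at each $\fp_x$, and it has negative valuation at the other primes of $\Delta(w)$. So $a\in Y(u,w,c)$, and we conclude that $Y(u,w,c)=A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:storing}]
For (1), put
$$W(t)=\bigcup_{(u,w,c)\in V_3(t)}Y(u,w,c).$$
This defines a Diophantine set whose fibres are finite unions of finite sets. By Propositions \ref{prop:parameters} and \ref{prop:Y}, every finite subset of $K$ is a fibre.

For (2), put
$$Z(u,w,c)=\bigl\{x\in K\mid x\notin Y(u,w,c),\text{ and either }x=0\text{ or }x-1\in Y(u,w,c)\bigr\}.$$
Membership in $Y(u,w,c)$ is bi-Diophantine, so membership in $Z(u,w,c)$ is Diophantine. The set $Z(u,w,c)$ is finite, and it contains the least natural number outside $Y(u,w,c)$. If $a\in\N$ and $Y(u,w,c)=\{0,1,\dots,a-1\}$, then $Z(u,w,c)=\{a\}$. We define
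$$D_n(t)=\bigcup_{(u_1,w_1,c_1,\dots,u_n,w_n,c_n)\in V_{3n}(t)}\ \prod_{i=1}^nZ(u_i,w_i,c_i).$$
Then $D_n$ is Diophantine. Since $V_{3n}(t)$ is finite and nonempty, $D_n(t)$ is finite and meets $\N^n$. Given $\bfa\in\N^n$, Proposition \ref{prop:Y} provides $u_i,w_i,c_i\in\cP$ with $Z(u_i,w_i,c_i)=\{a_i\}$ for each $i$. By Proposition \ref{prop:parameters}(2) there is $t$ for which $V_{3n}(t)$ consists of this tuple of parameters alone. For this $t$ we have $D_n(t)=\{\bfa\}$.
\end{proof}

\section{Reduction to one universal quantifier}\label{sec:quantifiers}

Theorem \ref{thm:storing}(2) implies that every subset $C\subset K^k$ satisfies
\begin{equation}\label{eq:trade}
\N^k\subset C\iff\forall t\in K\ \exists\bfa\in D_k(t)\colon\bfa\in C.
\end{equation}
Indeed, the forward implication holds because each fibre meets $\N^k$. The reverse implication holds because each element of $\N^k$ is a whole fibre. We will use this in the following form.

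\begin{lemma}\label{lem:trade}
If $C\subset K^n\times K^k$ is Diophantine, then
$$\{\bfx\in K^n\mid(\bfx,\bfa)\in C\text{ for all }\bfa\in\N^k\}$$
is $\forall_1\exists$-definable.
\end{lemma}

\begin{proof}
Apply \eqref{eq:trade} to each fibre of $C$. The existence of $\bfa\in D_k(t)$ with $(\bfx,\bfa)\in C$ is a Diophantine condition on $(\bfx,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
Define $\rho\colon K^{d+2}\rightarrow K$ by
$$\rho(a_0,\dots,a_{d+1})=\sum_{i=1}^d\omega_i\,\frac{a_i-a_0}{a_{d+1}+1}$$
if $a_{d+1}\neq-1$, and by $0$ otherwise. This map is computable, its graph is Diophantine, and $\rho(\N^{d+2})=K$. We write $\rho_m\colon K^{m(d+2)}\rightarrow K^m$ for the product of $m$ copies of $\rho$.

In case (1) we may assume $m\geq1$. There is a Diophantine set $B\subset K^n\times K^m$ such that $\bfx\in A$ if and only if $(\bfx,\mathbf{t})\in B$ for all $\mathbf{t}\in K^m$. This holds if and only if $(\bfx,\rho_m(\bfa))\in B$ for all $\bfa\in\N^{m(d+2)}$, so Lemma \ref{lem:trade} applies.

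In case (2), the set of $\bfa\in\N^{n(d+2)}$ with $\rho_n(\bfa)\notin A$ is recursively enumerable. It is therefore the set of $\bfa$ for which $g(\bfa,\bfb)=0$ has a solution $\bfb\in\N^r$, for some polynomial $g$ over $\Z$. Hence $\bfx\in A$ if and only if
$$\rho_n(\bfa)\neq\bfx\quad\text{or}\quad g(\bfa,\bfb)\neq0$$
holds for all $(\bfa,\bfb)\in\N^{n(d+2)+r}$. The displayed condition is Diophantine over $K$ in $(\bfx,\bfa,\bfb)$, so Lemma \ref{lem:trade} applies again. Finally, $\Z$, $\Q$ and $\cO_K$ are computable subsets of $K$, so they fall under case (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
Let $B\subset\N$ be recursively enumerable and not computable. By Theorem \ref{thm:collapse}(2), the set $K\setminus B$ is $\forall_1\exists$-definable. If $G$ is a polynomial giving such a definition, then the set in the theorem is $\N\setminus B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
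The element $\pi$ from Section \ref{sec:finite} is neither a square nor a cube. So the polynomial
$$q(z_1,z_2)=\bigl(z_1^2-\pi(1-z_1z_2)^2\bigr)\bigl(z_2^3-\pi(1-z_1z_2)^3\bigr)$$
has no zero in $K^2$. As $q(1/z,z)=z$ for $z\neq0$, its image is $K^\times$. For a nonzero polynomial $G\in K[T,Y_1,\dots,Y_r]$, consider the map
$$K^{r+4}\rightarrow K^2,\qquad(t,\bfy,z_1,z_2,s)\mapsto\bigl(q(z_1,z_2)\,G(t,\bfy),\ t+s\,G(t,\bfy)\bigr).$$
Taking $(t,\bfy)$ with $G(t,\bfy)\neq0$ shows that the image contains $K^\times\times K$. A point $(0,b)$ is in the image if and only if $G(b,\bfy)=0$ has a solution. An algorithm for surjectivity would thus solve Problem \ref{prob} for $m=1$, contrary to Theorem \ref{thm:undecidable}.
\end{proof}

\end{document}
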